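# Limit laws for the number of lattice points in large three-dimensional convex bodies

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider a compact convex set $\Omega\subset\mathbb R^d$ which has the origin as an interior point and whose boundary is $C^\infty$ with everywhere positive Gaussian curvature. These assumptions are in force throughout. The lattice rest
$$E_\Omega(t)=\operatorname{card}(t\Omega\cap\mathbb Z^d)-t^d\operatorname{vol}(\Omega)$$
fluctuates irregularly. One would like to know its mean square and its distribution when $t$ is chosen at random from a long interval.

In the plane both are known. Heath-Brown [13], for the disk, and Bleher [3], for general $\Omega$, showed that $t^{-1/2}E_\Omega(t)$ is almost periodic in the mean and therefore has a limit distribution. For $d\ge4$, Iosevich, Sawyer and Seeger [17], improving on Müller [20], proved that the root mean square of $E_\Omega$ over $[R,2R]$ is $O(R^{d-2})$. This is attained by the ball.

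For $d=3$ we put $F_\Omega(t)=E_\Omega(t)/t$. For the unit ball $B$ one has
$$\frac1R\int_R^{2R}F_B(t)^2\,dt\sim\frac{16\pi^2}{21\zeta(3)}\log R.\tag{1.1}$$
This goes back to Jarník [18]; see also Bleher and Dyson [5] and, for lower order terms, [16]. The logarithm rules out almost periodicity in mean square, and the existence of a limit law for the sphere problem appears to have remained open. For a ball with a fixed Diophantine center the logarithm is absent, and a limit law was obtained by Bleher and Bourgain [4] (see also [19]). For general $\Omega$ it was shown in [17] that the mean square of $F_\Omega$ is $O(\log^2R)$. The known pointwise bounds are much larger; see Guo [12] and, for the ball, Bellotti and Kerr [1].

Our first result is a central limit theorem for the sphere problem.

**Theorem 1.1.** *Let $\sigma^2=16\pi^2/(21\zeta(3))$. For every real $x$,*
$$\lim_{R\to\infty}\frac1R\Big|\Big\{t\in[R,2R]:\ \frac{E_B(t)}{\sigma t\sqrt{\log t}}\le x\Big\}\Big|=\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-s^2/2}\,ds .$$

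This is a special case of a theorem valid for all $\Omega$, which also identifies the source of the logarithm. By a *rational ellipsoid* we mean a surface $\{x:q(x)=\lambda\}$, where $q$ is a positive definite form with integer coefficients and $\lambda>0$ is real.

**Theorem 1.2.** *For every $\Omega\subset\mathbb R^3$ there is $\sigma(\Omega)\ge0$ with the following properties.*

*(i) $\displaystyle\frac1R\int_R^{2R}F_\Omega(t)^2dt=(\sigma(\Omega)^2+o(1))\log R$.*

*(ii) If $t$ is uniformly distributed in $[R,2R]$, then $F_\Omega(t)/\sqrt{\log R}$ converges in distribution to the centered normal law of variance $\sigma(\Omega)^2$.*

*(iii) $\sigma(\Omega)>0$ if and only if $\partial\Omega$ meets some rational ellipsoid in a set of positive area.*

When $\sigma(\Omega)=0$ a different normalization is called for. Under a finite type condition, Bleher's planar theorem carries over. Let $h(\xi)=\max_{x\in\Omega}x\cdot\xi$, and let $\kappa(\xi)$ be the Gaussian curvature at the boundary point with outer normal direction $\xi$.

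**Theorem 1.3.** *Suppose that $\partial\Omega\subset\mathbb R^3$ nowhere has contact of infinite order with an ellipsoid centered at the origin. Let*
$$T_N(t)=-\frac1\pi\sum_{\substack{k\in\mathbb Z^3\\0<h(k)\le N}}\frac{\cos(2\pi th(k))}{|k|^2\sqrt{\kappa(k)}} .$$
*Then there is $c>0$ such that*
$$\limsup_{R\to\infty}\frac1R\int_R^{2R}|F_\Omega(t)-T_N(t)|^2dt=O(N^{-c}).\tag{1.2}$$
*Consequently $F_\Omega$ has a limit distribution, and*
$$\lim_{R\to\infty}\frac1R\int_R^{2R}F_\Omega(t)^2dt=\frac1{2\pi^2}\sum_{\lambda>0}\Big(\sum_{h(k)=\lambda}\frac1{|k|^2\sqrt{\kappa(k)}}\Big)^2\in(0,\infty).\tag{1.3}$$

The hypothesis holds for every real analytic boundary other than a centered ellipsoid. Among analytic bodies, the correct normalization thus remains undetermined only for the irrational centered ellipsoids, for which Theorem 1.2 gives $\sigma=0$.

The logarithm in (1.1) is produced by about $\log R$ dyadic blocks of frequencies of equal weight. We treat these as weakly dependent random variables, using Bernstein's blocking method as in the theory of lacunary series (cf. [22]). Fourth moments suffice for this, but we cannot afford a loss of $R^\varepsilon$ in them. They lead to the inequality
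$$|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le N^{\alpha-2},\qquad N/2<n_i\le N,$$
with $\alpha=1/2$ and $\alpha=-1$. Robert and Sargos [21] showed that it has $O(N^{2+\varepsilon})$ solutions. In §3 we prove the bound $O(N^2)$ for all $\alpha\ne0,1,2$.

Several ideas in §§3 and 4 are adapted from earlier work. Iteration between a counting problem and its dual appears in [17], [21] and in Huang [15]. Lattices attached to tangent planes are used to count rational points by Beresnevich and Yang [2], among others. The exceptional planes in §3 are analogous to the quasinull subspaces of Eskin, Margulis and Mozes [11]. In §4 we combine simple forms of the determinant method [6] and of linearization [9]. Theorem 1.3 also uses the quantitative Oppenheim theorem of [10].

*Notation:* We put $e(s)=e^{2\pi is}$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the fixed data (body, lattice, cutoff functions), and $A\approx B$ if $A\lesssim B\lesssim A$. The positive constants $C,c$ may change from line to line. A function is *flat* at a point if it vanishes there to infinite order.

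## 2. Preliminaries

From now on $d=3$ and $F=F_\Omega$. The support function $h$ is the Minkowski functional of the polar body $\Omega^*$. The body $\Omega^*$ again satisfies our assumptions, and the Hessian of $h^2$ is positive definite away from the origin.

Fix a nonnegative $W\in C_0^\infty(0,\infty)$ with integral 1, and set
$$\langle f\rangle=\frac1R\int f(t)W(t/R)\,dt,\qquad\|f\|_r=\langle|f|^r\rangle^{1/r}.$$
By approximating $\chi_{[1,2]}$ from above and below, it suffices to prove the theorems for these averages, with arbitrary $W$.

If $P$ is a polynomial of degree at most $m$, $B$ is a ball of radius $r$, and $S=\sup_B|P|>0$, then
$$\sup_B|\nabla^jP|\lesssim r^{-j}S,\qquad|\{p\in B:|P(p)|\le\delta S\}|\lesssim\delta^{1/m}|B|.\tag{2.1}$$
The second estimate is the Remez inequality [7]. We also use van der Corput's sublevel estimate: if $|f^{(m)}|\ge1$ on an interval, then $|f|\le\delta$ on a subset of measure $O(\delta^{1/m})$.

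Let $\Lambda\subset\mathbb R^n$ be a lattice of covolume $\approx1$ with successive minima $\lambda_1\le\dots\le\lambda_n$. Then $\Lambda$ has a basis of lengths $\approx\lambda_i$, and (see [8])
$$\lambda_1\cdots\lambda_n\approx1,\qquad\lambda_n(\Lambda)\lambda_1(\Lambda^*)\approx1,\qquad\operatorname{card}\{z\in\Lambda:|z|\le C\}\lesssim\max_{0\le j\le n}(\lambda_1\cdots\lambda_j)^{-1}.\tag{2.2}$$

**Definitions.** Let $\varrho\ge0$ be smooth and radial, with integral 1 and support in $\Omega$. Put $a(\xi)=\kappa(\xi)^{-1/2}h(\xi)^2|\xi|^{-2}$, which is homogeneous of degree 0, and
$$D^\pm_\varepsilon(t)=-\frac1\pi\operatorname{Re}\sum_{k\neq0}\widehat\varrho(\varepsilon k)\frac{a(k)}{h(k)^2}\,e\big((t\pm\varepsilon)h(k)\big).$$

### Three standard lemmas

**Lemma 2.1.** *(i) For finite families $\mathcal A,\mathcal B$ of real numbers let $n(\mathcal A,\mathcal B;\delta)$ count the pairs at distance at most $\delta$. Then for $L\ge1$,*
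$$n(\mathcal A,\mathcal B;L\delta)\lesssim L\,n(\mathcal A,\mathcal A;\delta)^{1/2}n(\mathcal B,\mathcal B;\delta)^{1/2}.$$

*(ii) Let $\phi(s)=s$ or $s^2$, let $\lambda_k\in\mathbb R$, and suppose that $|b_k|,|b_k'|,|b_k''|\le B_k$ on $\operatorname{supp}W$. Then*
$$\Big\|\sum_kb_k(t/R)e(\lambda_k\phi(t/R))\Big\|_2^2\lesssim\sum_kB_k^2\operatorname{card}\{l:|\lambda_l-\lambda_k|\le1\}.$$

**Proof.** For (i), sort the numbers into intervals of length $\delta$ and use the Cauchy–Schwarz inequality. In (ii), two integrations by parts give the bound $\sum_{k,l}B_kB_l(1+|\lambda_k-\lambda_l|)^{-2}$. Sorting into unit intervals shows that this is $\lesssim\sum_{|\lambda_k-\lambda_l|\le1}B_kB_l$, and $2B_kB_l\le B_k^2+B_l^2$. ∎

**Lemma 2.2.** *For $0<\varepsilon\le1/R$ and any real function $G$,*
$$\|F-G\|_2\lesssim\sum_\pm\|D_\varepsilon^\pm-G\|_2+R\varepsilon+R^{-1}\log(1/\varepsilon).$$

**Proof.** With $\varrho_\varepsilon=\varepsilon^{-3}\varrho(\cdot/\varepsilon)$ we have $\chi_{(t-\varepsilon)\Omega}*\varrho_\varepsilon\le\chi_{t\Omega}\le\chi_{(t+\varepsilon)\Omega}*\varrho_\varepsilon$. Sum over $\mathbb Z^3$, apply Poisson summation, and insert the expansion ([14], §7.7)
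$$\widehat{\chi_\Omega}(\xi)=-\frac{\kappa(\xi)^{-1/2}e(-h(\xi))+\kappa(-\xi)^{-1/2}e(h(-\xi))}{2\pi|\xi|^2}+O(|\xi|^{-3}).$$
Since $D_\varepsilon^\pm=O(1/\varepsilon)$, we obtain $D_\varepsilon^-\le F\le D_\varepsilon^+$ up to errors $O(t\varepsilon+t^{-1}\log(1/\varepsilon))$. ∎

For a positive definite integral ternary form $q$ let
$$G(b/s)=s^{-3}\sum_{k\bmod s}e(bq(k)/s),\qquad\mathfrak S_H(n)=\sum_{s\le H}\ \sum_{\substack{b\bmod s\\(b,s)=1}}G(b/s)e(-bn/s).$$
The sequence $\mathfrak S_H$ is real and periodic.

**Lemma 2.3.** *Let $\omega$ be smooth and homogeneous of degree 0. Put $r(n)=\sum_{q(k)=n}\omega(k)$ and $\bar\omega=\frac32\int_{q\le1}\omega$. Then*
$$\limsup_{X\to\infty}\frac1X\sum_{n\le X}\big|n^{-1/2}r(n)-\bar\omega\,\mathfrak S_H(n)\big|^2\le C_{q,\omega}H^{-1}.$$

**Proof.** For $w\in C_0^\infty(0,\infty)$ put
$$f(x)=\sum_nw(n/X)r(n)e(nx),\qquad f_H(x)=\bar\omega\sum_nw(n/X)\sqrt n\,\mathfrak S_H(n)e(nx).$$
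Write $x=b/s+\vartheta$ with $(b,s)=1$, $s\le X^{1/2}$ and $|\vartheta|\le s^{-1}X^{-1/2}$. In $f$, apply Poisson summation to the residue classes of $k$ modulo $s$.

The normalized Gauss sums are $O(s^{-3/2})$. The integral belonging to the frequency $m/s$ is $O(X^{3/2}(1+X|\vartheta|)^{-3/2})$ for every $m\in\mathbb Z^3$, and it is $O(X^{3/2}(X^{1/2}|m|/s)^{-4})$ for $|m|\ge C$. Hence
$$|f(x)|\lesssim X^{3/2}s^{-3/2}(1+X|\vartheta|)^{-3/2}.$$

Outside the arcs $s\le H$, $|\vartheta|\le H/X$, the integral of $|f|^2$ is therefore $O(X^2/H)$. The same holds for $f_H$ by summation by parts. On these arcs, both functions equal
$$\bar\omega\,G(b/s)\int w(y/X)\sqrt y\,e(\vartheta y)\,dy+o(X^{3/2}).$$
Parseval's identity and a dyadic summation finish the proof. ∎

## 3. Lattice points near cones

We count points of a lattice $\Gamma\subset\mathbb R^n$ near a cone $\mathcal C=\{\Phi=0\}$ in two cases.

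* **(A)** $n=6$, $\Gamma=\mathbb Z^6$, and $\Phi(u,v)=h(u)^2-h(v)^2$ for $u,v\in\mathbb R^3\setminus\{0\}$.
* **(B)** $n=4$, $\Gamma=\prod_{i=1}^4\theta_i\mathbb Z$ with fixed $\theta_i>0$, and $\Phi(x)=x_1^\alpha+x_2^\alpha-x_3^\alpha-x_4^\alpha$ on the positive orthant, where $\alpha\ne0,1,2$.

Up to changes of sign of the coordinates, the cone of normals to $\mathcal C$ is of the same kind, with $\Omega^*$ in place of $\Omega$, or $\alpha^*=\alpha/(\alpha-1)$ in place of $\alpha$.

In both cases $\Phi''$ is nonsingular. By Euler's relation, the tangent space at $x\in\mathcal C$ is the $\Phi''$-orthogonal complement of $x$, so $\Phi''$ is nondegenerate on it modulo $x$. Near any of its rays we can therefore choose linear coordinates $x=(x_0,x',x_*)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$ in which $\mathcal C$ consists of the positive multiples of
$$\gamma(p)=(1,p,\varphi(p)),\qquad\det\varphi''\neq0 .$$
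In case (A) the signature of $\varphi''$ is $(2,2)$.

A *patch* is given by such coordinates and a small ball $U$, such that $\varphi$ is defined and $\nabla\varphi$ is injective near the closure of $3U$. Sets of points $p$ will be measured inside $2U$. Finitely many patches cover any compact part of $\mathcal C$.

Put $p_x=x'/x_0$. For a fixed constant $C_0$, large $K$ and $0<\varepsilon\le1$ let
$$\mathcal S_{K,\varepsilon}=\{x\in\Gamma:\ K/C_0\le x_0\le C_0K,\ \ p_x\in U,\ \ |x_*-x_0\varphi(p_x)|\le C_0\varepsilon/K\},$$
and $\mathcal S_K=\mathcal S_{K,1}$. In case (B) we call $x$ *trivial* if $|x_1-x_3|$ and $|x_2-x_4|$ are both at most $K^{-1/2}$, or if this holds with $x_3,x_4$ interchanged. There are $O(K^2)$ trivial points. In case (A) no point is called trivial. Set
$$\nu_K(p)=\operatorname{card}\{x\in\mathcal S_K\text{ nontrivial}:\ |p_x-p|\le1/K\}.$$

**Proposition 3.1.** *We have $\operatorname{card}\mathcal S_K\lesssim K^{n-2}$, and there is $r>1$ such that $\int\nu_K^r\,dp\lesssim1$. In particular, every set $\mathcal S'\subset\mathcal S_K$ of nontrivial points satisfies*
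$$\operatorname{card}\mathcal S'\lesssim K^{n-2}\Big|\bigcup_{x\in\mathcal S'}B(p_x,1/K)\Big|^{c}.\tag{3.1}$$

We deduce this from an inequality which improves itself. In case (A), let $N(X)$ count the $(u,v)\in\mathbb Z^6$ with $h(u),h(v)\in(X/2,X]$ and $|h(u)-h(v)|\le1/X$. In case (B), let it count the $x\in\mathbb Z^4\cap(X/2,X]^4$ with $|\Phi(x)|\le X^{\alpha-2}$. Let $N^*(X)$ be the same quantity for $\Omega^*$ or $\alpha^*$, and put
$$\mathcal J(K)=1+\sup_{X\le K}X^{2-n}\big(N(X)+N^*(X)\big)<\infty.$$

By Lemma 2.1(i), the number of $x\in\Gamma$ with $|x|\approx X$ that lie within $O(1/X)$ of a given patch is
$$\lesssim X^{n-2}\mathcal J(CX).\tag{3.2}$$
The same holds for $\Gamma^*$ and the cone of normals. (In case (B), split the variables dyadically. Apply the lemma first to the sums $x_1^\alpha+x_2^\alpha$, $x_3^\alpha+x_4^\alpha$, and then to the differences $x_i^\alpha-\tilde x_i^\alpha$.)

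We shall prove that for some $r_0>1$,
$$|\{p:\nu_K(p)\ge b\}|\lesssim b^{-r_0}\mathcal J(K),\qquad b\ge1.\tag{3.3}$$
This gives $\int\nu_K\lesssim\mathcal J(K)^{1/r_0}$, and so $\operatorname{card}\mathcal S_K\lesssim K^{n-2}\mathcal J(K)^{1/r_0}$. Applying this to both cones, with $\Gamma=\mathbb Z^n$ and at all scales up to $K$, we obtain
$$\mathcal J(K)\lesssim\mathcal J(K)^{1/r_0}.$$
Thus $\mathcal J$ is bounded, and Proposition 3.1 follows from (3.3) and Hölder's inequality.

### A family of lattices

Define a linear map of determinant one by
$$g_p^Kx=\Big(\frac{x_0}K,\ \ x'-x_0p,\ \ K\big[x_*-x_0\varphi(p)-\nabla\varphi(p)\cdot(x'-x_0p)\big]\Big).$$
Its inverse takes the standard basis to $K\gamma(p)$, $\partial_i\gamma(p)$, $K^{-1}e_*$, where $e_*=(0,0,1)$. By Taylor's formula,
$$\|g_p^K(g_{p'}^K)^{-1}\|\lesssim1\quad\text{if }|p-p'|\lesssim1/K.\tag{3.4}$$
Let $\Lambda_p^K=g_p^K\Gamma$, and let $\beta_K(p)=\max\{1,\lambda_1^{-1},\lambda_n\}$, where the $\lambda_i$ are the minima of $\Lambda_p^K$. The points counted by $\nu_K(p)$ satisfy $|g_p^Kx|\lesssim1$. By (2.2),
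$$\nu_K\lesssim\beta_K^3\ \text{ in case (A)},\qquad\nu_K\lesssim\beta_K+(\lambda_1\lambda_2)^{-1}\ \text{ in case (B)}.\tag{3.5}$$

**Lemma 3.2.** *For $b\ge1$ we have $|\{p:\beta_K(p)\ge b\}|\lesssim b^{2-n}\mathcal J(K)$.*

**Proof.** We may assume that $\lambda=1/b$ is small. Suppose that $0\ne x\in\Gamma$ and $|g_p^Kx|\le\lambda$. Then $|x|\lesssim|x_0|+\lambda$, so $|x_0|\gtrsim1$. After a change of sign, $X/2<x_0\le X$ with $X=2^{-i}\lambda K$ and $i\ge0$. We have $|p_x-p|\le2\lambda/X$ and
$$|x_*-x_0\varphi(p_x)|\lesssim\lambda/K+\lambda^2/X\lesssim\lambda^2/X.$$
By (3.2) there are $O(X^{n-2}\mathcal J(K))$ such $x$.

For each of them, $p$ lies in $B(p_x,2\lambda/X)$ and satisfies
$$\big|x_*/x_0-\varphi(p)-\nabla\varphi(p)\cdot(p_x-p)\big|\le2\lambda/(KX).$$
The function inside the absolute value has Hessian $\varphi''(p_x)+O(\lambda)$ in $p$. The sublevel estimate, applied on parallel lines, confines $p$ to a set of measure
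$$\lesssim(\lambda/X)^{n-3}(\lambda/(KX))^{1/2}=2^{-i/2}(\lambda/X)^{n-2}.$$
Summing over $x$ and $i$ gives the desired bound for $\{\lambda_1\le\lambda\}$.

Next put $p^*=-\nabla\varphi(p)$ and $\varphi^*(p^*)=p\cdot\nabla\varphi(p)-\varphi(p)$, so that $\nabla\varphi^*(p^*)=-p$. The inverse transpose of $g_p^K$ is
$$\xi\mapsto\big(K\xi\cdot\gamma(p),\ \xi'-\xi_*p^*,\ \xi_*/K\big).$$
After interchanging the first and last coordinates, this is the map $g^K_{p^*}$ associated with $\varphi^*$, that is, with the cone of normals. So the same argument bounds the set where the dual lattice has a short vector. By (2.2) this handles $\lambda_n$. ∎

In case (A), (3.5) and Lemma 3.2 give (3.3) with $r_0=4/3$. In case (B) the estimate $(\lambda_1\lambda_2)^{-1}\le\beta_K^2$ gives only $r_0=1$, and we have to use that $\alpha\ne2$.

### Planes with many lattice points

For the rest of this section we are in case (B). Given $x\in\mathcal S_K$ and a unit vector $(0,v,v_*)$, consider
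$$y(\tau)=x/x_0+\tau(0,v,v_*),\qquad f(\tau)=x_*/x_0+\tau v_*-\varphi(p_x+\tau v).\tag{3.6}$$
Note that $|f(0)|\lesssim K^{-2}$.

**Lemma 3.3.** *If $x$ is nontrivial and $K$ is large, then $\max_{1\le j\le3}|f^{(j)}(0)|\gtrsim K^{-3/2}$.*

**Proof.** Let $\delta=\max_{0\le j\le3}|f^{(j)}(0)|$, which we may assume to be small. In the original coordinates $y_i(\tau)=y_i(0)(1+\tau u_i)$, where $|u_i|\lesssim1$ and $\max|u_i-u_j|\gtrsim1$. The function $\Phi(y(\tau))$ is a smooth multiple of $f(\tau)$, and $\alpha(\alpha-1)(\alpha-2)\ne0$. Hence
$$\sum_{i=1}^4c_iP(u_i)=O(\delta)$$
for every polynomial $P$ of degree at most 3 with bounded coefficients. Here $c_i=\pm y_i(0)^\alpha$, with the signs occurring in $\Phi$. In particular $\prod_{j\ne i}|u_i-u_j|\lesssim\delta$ for each $i$.

A gap of size $\gtrsim1$ divides the $u_i$ into two groups, and by the last inequality neither group is a singleton. So the groups are $\{i,i'\}$ and $\{j,j'\}$, with $|u_i-u_{i'}|+|u_j-u_{j'}|\lesssim\delta$. Taking $P(u)=u-u_j$ and $P(u)=u-u_i$ gives $|c_i+c_{i'}|+|c_j+c_{j'}|\lesssim\delta$. The signs in each pair are therefore opposite, and $|x_i-x_{i'}|+|x_j-x_{j'}|\lesssim K\delta$. Since $x$ is nontrivial, $\delta\gtrsim K^{-3/2}$. This is much larger than $|f(0)|$. ∎

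**Proof of (3.3) in case (B).** Let $\mu$ be a small dyadic number. Call a nontrivial $x\in\mathcal S_K$ *$\mu$-rich* if at $p=p_x$ we have
$$\mu/2<\lambda_1\lambda_2\le\mu,\qquad\beta_K\le\mu^{-3/5}.$$
Suppose that $\nu_K(p)\ge b$ with $b$ large. By (3.4) and (3.5), either $\beta_K(p)\gtrsim b^{3/5}$, or $|p-p_x|\le1/K$ for a $\mu$-rich $x$ with $\mu\lesssim1/b$. The first alternative holds on a set of measure $O(b^{-6/5}\mathcal J(K))$. It thus suffices to prove
$$\Big|\bigcup_{x\ \mu\text{-rich}}B(p_x,1/K)\Big|\lesssim\mu^{1+1/280}\mathcal J(K).\tag{3.7}$$

*Step 1: the plane of a rich point.* For a plane $V$ spanned by vectors of $\Gamma$, let $w(V)$ be the exterior product of a basis of $V\cap\Gamma$. If $x$ is $\mu$-rich, then $\lambda_3\gtrsim\mu^{-2/5}$ at $p_x$, by (2.2). Let $V_x$ be the plane corresponding to the first two minima, and $w_x=w(V_x)$. Then $x\in V_x$, and
$$|g_{p_x}^Kw_x|\le\mu,\qquad|g_{p_x}^Kw(V)|\gtrsim\lambda_1\lambda_3\gtrsim\mu^{1/5}\quad\text{for }V\ne V_x.\tag{3.8}$$
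Since $1\lesssim|w_x|\lesssim K|g_{p_x}^Kw_x|$, we have $\mu\gtrsim1/K$. Put $s=\mu^{-1/20}\lesssim K^{1/20}$. Passing between $g_p^K$ and $g_p^{K/s}$ changes the norm of a 2-vector by a factor of at most $s$.

*Step 2: a tube.* Parametrize the line $V_x\cap\{x_0=1\}$ as in (3.6). Let $\ell_x$ be the least $\ell\ge s/K$ for which
$$\max_{1\le j\le14}|f^{(j)}(0)|\,\ell^j\ge sK^{-2}.$$
By Lemma 3.3, $\ell_x\lesssim K^{-3/20}$, so that $\ell_x^{15}\lesssim K^{-2}$. Call $x$ *short* if $\ell_x=s/K$, and *long* otherwise. For long $x$ and $|\tau|\lesssim\ell_x$, Taylor's formula gives
$$|f(\tau)|\lesssim sK^{-2},\qquad|f'(\tau)|\lesssim K^{-1},\qquad|f''(\tau)|\lesssim(K\ell_x)^{-1}.\tag{3.9}$$
In particular $|v|\approx1$ for long $x$. Let $\mathcal T_x$ be the $s/K$-neighborhood of the segment $\{p_x+\tau v:|\tau|\le\ell_x\}$. In both cases $|\mathcal T_x|\approx s\ell_x/K$. We write $C\mathcal T_x$ for its dilate about $p_x$.

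The points $\tilde x\in V_x\cap\mathcal S_K$ with $p_{\tilde x}\in C\mathcal T_x$ correspond to parameters $|\tau|\lesssim\ell_x$ with $|f(\tau)|\lesssim K^{-2}$. Apply (2.1) to the Taylor polynomial of $f$ of degree 14. It shows that these parameters lie in $O(1)$ intervals of length $O(s^{-1/14}\ell_x)$. Hence
$$\Big|\bigcup\big\{B(p_{\tilde x},1/K):\ \tilde x\in V_x\cap\mathcal S_K,\ p_{\tilde x}\in C\mathcal T_x\big\}\Big|\lesssim s^{-15/14}|\mathcal T_x|.\tag{3.10}$$

*Step 3: the union of the tubes is small.* We claim that
$$|g_p^{K/s}w_x|\lesssim s\mu\qquad\text{for }p\in C\mathcal T_x.\tag{3.11}$$
For short $x$ this follows from (3.8) and from (3.4) at scale $K/s$. For long $x$ write $w_x=H\,y(\tau)\wedge\dot y$, with $H$ independent of $\tau$. At $p=p_x+\tau v$ we have
$$g_p^Xy(\tau)=(1/X,0,Xf(\tau)),\qquad g_p^X\dot y=(0,v,Xf'(\tau)).$$
Taking $X=K$ and $\tau=0$ gives $|H|\lesssim K\mu$. Taking $X=K/s$ and using (3.9) and (3.4) then gives (3.11).

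It follows that $\beta_{K/s}\gtrsim(s\mu)^{-1/2}$ on $\mathcal T_x$. By Lemma 3.2,
$$\Big|\bigcup_x\mathcal T_x\Big|\lesssim s\mu\,\mathcal J(K).\tag{3.12}$$

*Step 4: covering.* Let $x$ be long. We have $f''=-\varphi''(v,v)$ and $K\ell_x\ge s$, with $s$ large. By (3.9), $\varphi''$ is indefinite, and along the whole segment $v$ makes an angle $O(1/(K\ell_x))$ with one of the two null direction fields of $\varphi''$. This divides the long points into two classes. Add the short points to the first class.

Suppose that $x,\tilde x$ are in the same class, that $\ell_{\tilde x}\le\ell_x$, and that their tubes meet. Then $p_{\tilde x}\in C\mathcal T_x$. This is clear if $\tilde x$ is short. If $\tilde x$ is long, it holds because the angle between the two segments is $O(1/(K\ell_{\tilde x})+s/K)$. By (3.11),
$$|g^K_{p_{\tilde x}}w_x|\lesssim s^2\mu=\mu^{9/10}.$$
Now (3.8), applied to $\tilde x$, forces $V_{\tilde x}=V_x$. In particular $\tilde x\in V_x$.

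In each class select a maximal disjoint family of tubes, in order of decreasing $\ell_x$. Every $\mu$-rich point then occurs in (3.10) for some selected $x$. By (3.12), the left side of (3.7) is $\lesssim s^{-1/14}\mu\,\mathcal J(K)$. This proves (3.7) and completes the proof of Proposition 3.1. ∎

## 4. Contact with quadrics

We now determine when the bound in case (A) can be improved.

Consider the functions $\sqrt{\theta q}$, with $\theta>0$ and $q$ positive definite and integral, for which $h-\sqrt{\theta q}$ is flat on a subset of $S^2$ of positive measure. For distinct functions the sets of flat points are compact and disjoint, so there are at most countably many. We denote the functions by $h_i=\sqrt{\theta_iq_i}$ and their sets of flat points by $Z_i$, and we put $Z=\bigcup_iZ_i$.

A smooth function is flat at each density point of its zero set. Moreover, two support functions agree to infinite order at $u$ exactly when the boundaries have contact of infinite order at the point with normal $u$. Thus $Z\ne\emptyset$ if and only if $\partial\Omega$ meets a rational ellipsoid in a set of positive area.

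For $Y\subset S^2$ let $Y^{(\delta)}$ be its $\delta$-neighborhood, and put
$$\mathfrak N(K,\varepsilon;Y)=K^{-4}\operatorname{card}\{(k,l)\in\mathbb Z^6:\ K/2<|k|\le K,\ k/|k|\in Y,\ |h(k)-h(l)|\le\varepsilon/K\}.$$

**Proposition 4.1.** *(i) $\mathfrak N(K,1;Y)\lesssim|Y^{(C/K)}|^c$, and $\mathfrak N(K,L;S^2)\lesssim L$ for $1\le L\le K$.*

*(ii) If $Y$ is compact, then $\displaystyle\limsup_{K\to\infty,\ \varepsilon\to0}\mathfrak N(K,\varepsilon;Y)\lesssim|Y\cap Z|^c$.*

*(iii) Under the hypothesis of Theorem 1.3, $\mathfrak N(K,\varepsilon;S^2)\lesssim(\varepsilon+1/K)^c$ for $\varepsilon\le1$.*

We work in a patch and introduce the osculating form
$$Q_p(z)=z_0z_*-\tfrac12\varphi''(p)(z',z'),$$
which has signature $(3,3)$. For every $X>0$,
$$Q_p(g_p^Xx)=x_0\big(x_*-x_0\varphi(p_x)\big)+O(x_0^2|p_x-p|^3).\tag{4.1}$$

For a quadratic form $A$ on $\mathbb R^6$ let $\|A\|$ be the largest absolute value of its coefficients. Put
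$$A_p=A\circ(g_p^K)^{-1},\qquad\psi_A=A\circ\gamma,\qquad b_A(p)=2A(\gamma(p),e_*),$$
where $A(\cdot,\cdot)$ is the associated bilinear form. Expanding, we find $A_p=b_A(p)Q_p+D_A(p)$ with
$$D_A(p)=K^2\psi_Az_0^2+Kz_0\nabla\psi_A\cdot z'+\tfrac12\psi_A''(z',z')+K^{-1}z_*\nabla b_A\cdot z'+K^{-2}A(e_*)z_*^2.\tag{4.2}$$

We shall need the inequality
$$\|A\|\lesssim|b_A(p)|+\sum_{j\le4}|\nabla^j\psi_A(p)|.\tag{4.3}$$
By compactness it suffices to show that $A=0$ when the right side vanishes. In that case (4.2), with $K=1$, shows that $A_p=z_*(L(z')+\eta z_*)$ with $L$ linear. The cubic Taylor terms of $\psi_A$ give $L=0$, and the quartic terms then give $\eta=0$.

An *integral form* is a nonzero form with integer coefficients with respect to $\Gamma$. We call $p$ *$(M,\delta)$-resonant* at scale $K$ if $\beta_K(p)\le M$ and $\|A_p-bQ_p\|\le\delta$ for some integral form $A$ and some $|b|\le M$. Let
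$$\mathcal Z(M,K)=\{p:\ |\psi_A(p)|\le K^{-2}\text{ for some integral form }A\text{ with }\|A\|\le M\}.$$

**Lemma 4.2.** *Let $M\ge2$ and $K\ge M^C$. The $(M,\delta)$-resonant points outside $\mathcal Z(M^C,K)$ form a set of measure at most $M^C(\delta+1/K)^c$.*

**Proof.** Let $\delta_0=M^{-C_1}$, with $C_1$ a large constant. We may assume that $\delta+1/K\le\delta_0^2$.

If $\beta_K(p)\le M$, then $\Lambda_p^K$ has a basis whose matrix and inverse matrix are bounded by $M^C$. At such a point there is, up to sign, at most one primitive integral form with $|b_A(p)|\lesssim M$ and $\|D_A(p)\|\le\delta_0$. Indeed, express two such forms in this basis. The $2\times2$ minors of their coefficient vectors are integers of size at most $M^C\delta_0<1$, so they vanish.

Let $p$ be resonant, with primitive form $A$. Then
$$\|D_A(p)\|\lesssim\delta,\qquad|\det A|\lesssim M^6,\qquad\|A\|\lesssim MK^2.$$
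Let $B_p$ be the largest closed ball about $p$, of radius at most $K^{-1/10}$, on which $\|D_A\|\le\delta_0$. Since $\det A_{p'}$ does not depend on $p'$, we have $|b_A|\lesssim M$ on $B_p$. Also, on $B_p$ the function $D_A$ differs from its Taylor polynomial of degree 60 by $O(MK^{4-61/10})=O(1/K)$.

If the radius is $K^{-1/10}$, then $|\psi_A|\le K^{-2}$ on $B_p$. By (2.1), the derivatives of $\psi_A$ at $p$ of order at most 4 are $O(1)$. Now (4.3) shows that $p\in\mathcal Z(CM,K)$.

Otherwise $\sup_{B_p}\|D_A\|=\delta_0$. By uniqueness, every resonant $p'\in B_p$ has primitive form $\pm A$, so $\|D_A(p')\|\lesssim\delta$. By (2.1), such points fill a proportion $O(((\delta+1/K)/\delta_0)^{1/60})$ of $B_p$. The Besicovitch covering theorem finishes the proof. ∎

**Lemma 4.3.** *Let $\mathcal E=\bigcup_{x\in\mathcal S_{K,\varepsilon}}B(p_x,1/K)$. For $M\ge2$ and $K\ge M^C$,*
$$|\mathcal E\setminus\mathcal Z(M^C,K)|\lesssim M^{-1/4}+M^C(\varepsilon+1/K)^c.$$

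**Proof.** We may assume that $\varepsilon'=\varepsilon+1/K$ is smaller than a large negative power of $M$. By Lemma 3.2, the set where $\beta_K>M$ has measure $O(M^{-4})$. So let $p\in\mathcal E$ with $\beta_K(p)\le M$.

Consider the vectors $z=g_p^Kx$ with $x\in\mathcal S_{K,\varepsilon}$ and $|p_x-p|\le2M/K$. They satisfy $|z|\lesssim M^2$, and $|Q_p(z)|\lesssim M^3\varepsilon'$ by (4.1). Let $\mathcal W$ be the space of quadratic forms vanishing at all of them. In the basis of $\Lambda_p^K$ used above, $\mathcal W$ is defined by linear equations with integer coefficients bounded by $M^C$. By Cramer's rule, $\mathcal W$ is spanned by forms $A_p$ with $A$ integral and $\|A_p\|\le M^C$, and
$$\operatorname{dist}(Q_p,\mathcal W)\le M^C\varepsilon'.$$
In particular $\mathcal W\ne0$. If $\dim\mathcal W=1$, then $p$ is $(M^C,M^C\varepsilon')$-resonant, and Lemma 4.2 applies.

If $\dim\mathcal W\ge2$, choose $Q'\in\mathcal W$ of norm 1 with no $z_0z_*$ term, and put
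$$P(w)=Q'\big(1,w,\tfrac12\varphi''(p)(w,w)\big).$$
By (4.3), applied to the osculating paraboloid, $S=\sup_{|w|\le2M}|P|\gtrsim1$. At the points $w=K(p_x-p)$ under consideration we have $|P(w)|\lesssim M^5\varepsilon'\le1/M$. By the first part of (2.1), $|P|\lesssim S/M$ within distance 1 of these points. Since $\deg P\le4$, the second part gives
$$|\mathcal E\cap B(p,M/K)|\lesssim M^{-1/4}|B(p,M/K)|.$$
Cover the set of such $p$ by boundedly overlapping balls of this kind. It follows that its measure is $O(M^{-1/4})$. ∎

Write $\gamma(p)=(u,v)\in\mathbb R^3\times\mathbb R^3$ and $\pi(p)=u/|u|$. The map $\pi$ is a submersion into $S^2$.

**Lemma 4.4.** *Let $A\ne0$ be a real quadratic form. If $\psi_A$ is flat at $p$, then $h^2$ agrees to infinite order at $\pi(p)$ with a positive definite quadratic form. If $A$ is integral, then $\pi(p)\in Z$ for almost every zero $p$ of $\psi_A$.*

**Proof.** The cone $\mathcal C$ is generated by $\partial\Omega^*\times\partial\Omega^*$. Write $A=q(u)+B(u,v)+\tilde q(v)$ with $B$ bilinear, and suppose that its restriction to this product is flat at $(u_0,v_0)$. The first and second derivatives of a parametrization of $\partial\Omega^*$ span $\mathbb R^3$. So the vanishing of the mixed derivatives gives $B=0$.

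Put $\lambda=q(u_0)=-\tilde q(v_0)$. By homogeneity, $q-\lambda h^2$ is flat at $u_0$ and $\tilde q+\lambda h^2$ is flat at $v_0$. Since $A\ne0$ we have $\lambda\ne0$. The form $q/\lambda$ is positive definite because the Hessian of $h^2$ is.

Now let $A$ be integral, and suppose that the zero set of $\psi_A$ has positive measure. By the first part, applied at a density point, this set is given by $q(u)=-\tilde q(v)$, with $q$ definite. By Fubini's theorem, for almost every such $(u,v)$ the level set of $q|_{\partial\Omega^*}$ through $u$ has positive measure. There are countably many such level sets, and each projects into some $Z_i$ up to a null set. ∎

**Proof of Proposition 4.1.** If $x=(k,l)\in\mathcal S_K$ and $k/|k|\in Y$, then $B(p_x,1/K)\subset\pi^{-1}(Y^{(C/K)})$. So (i) follows from (3.1) and Lemma 2.1(i).

In the same way, (3.1) and Lemma 4.3 bound the contribution of a patch to $\mathfrak N(K,\varepsilon;Y)$ by a constant times
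$$\Big(|\pi^{-1}(Y^{(C/K)})\cap\mathcal Z(M^C,K)|+M^{-1/4}+M^C(\varepsilon+1/K)^c\Big)^c.\tag{4.4}$$
Fix $M$ and let $K\to\infty$. The set in the first term decreases to the part of $\pi^{-1}(Y)$ on which one of finitely many $\psi_A$ vanishes. By Lemma 4.4 this part has measure $O(|Y\cap Z|)$. Letting $M\to\infty$ gives (ii).

Under the hypothesis of Theorem 1.3, no $\psi_A$ with $A\neq0$ is flat anywhere. By compactness there is $m\ge1$ such that $\sum_{j\le m}|\nabla^j\psi_A|\gtrsim\|A\|$ for all $A$. Apply the sublevel estimate locally on lines, and sum over the $O(M^{21})$ integral forms of norm at most $M$. This yields
$$|\mathcal Z(M,K)|\lesssim M^{21}K^{-2/m}.\tag{4.5}$$
We obtain (iii) by taking $M$ in (4.4) to be a small power of $(\varepsilon+1/K)^{-1}$. ∎

## 5. A central limit theorem for exponential sums

Call a function $\mathfrak c$ on $(0,\infty)$ *elementary* if it is a finite sum of periodic functions on progressions $\theta\mathbb Z$, each extended by zero. By merging commensurable progressions we may assume that the ratios of the $\theta$'s are irrational. Put
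$$\mathfrak m(\mathfrak c)=\lim_{X\to\infty}\frac1X\sum_{0<y\le X}|\mathfrak c(y)|^2,\qquad G_{\mathfrak c}(t)=\operatorname{Re}\sum_{0<y\le R^2}\mathfrak c(y)y^{-1/2}e(t\sqrt y).$$

**Proposition 5.1.** *Let $\mathfrak c$ be real and elementary, and $\mathfrak m=\mathfrak m(\mathfrak c)$. Then, as $R\to\infty$,*
$$\|G_{\mathfrak c}\|_2^2=(\mathfrak m+o(1))\log R,\qquad\big\langle\exp(i\tau G_{\mathfrak c}/\sqrt{\log R})\big\rangle\to e^{-\mathfrak m\tau^2/2}\quad(\tau\in\mathbb R).$$

In this section constants may depend on $\mathfrak c$. For arbitrary coefficients supported on our progressions, Lemma 2.1(ii) gives
$$\Big\|\sum_{0<y\le CR^2}b(y)e(t\sqrt y)\Big\|_2^2\lesssim\sum_y|b(y)|^2.\tag{5.1}$$
Let $J=\lfloor\log_2R\rfloor$ and $g=\lfloor J^{1/10}\rfloor$. For $g\le j\le J-g$ and smooth $\psi$ supported in $[1/4,4]$ put
$$S_j[\psi](t)=\sum_y\mathfrak c(y)y^{-1/2}\psi(2^{-j}\sqrt y)\,e(t\sqrt y).$$

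**Lemma 5.2.** *There is a fixed $m$ such that $\|S_j[\psi]\|_4\lesssim\|\psi\|_{C^m}$.*

**Proof.** Let $K=2^j$. If $K\le R^{1/3}$, put $N=K^2$ and $\alpha=1/2$, so that $R^{-1}\le N^{\alpha-2}$. Apply Lemma 2.1(ii) to $S_j[\psi]^2$. It bounds the fourth moment by a constant times
$$N^{-2}\operatorname{card}\{x_i\approx N:\ |x_1^\alpha+x_2^\alpha-x_3^\alpha-x_4^\alpha|\lesssim N^{\alpha-2}\},\tag{5.2}$$
where each $x_i$ runs through finitely many fixed progressions. By Proposition 3.1, this is $O(1)$.

If $K>R^{1/3}$, we first apply Poisson summation. To a summand of $\mathfrak c$ with period $\Pi$ associate the function on $\Pi^{-1}\mathbb Z$ given by
$$\xi\mapsto\Pi^{-1}\sum_{y\bmod\Pi}\mathfrak c(y)e(\xi y),$$
where $y$ runs over the progression of that summand. Let $\widehat{\mathfrak c}$ be the sum of these functions. It is elementary, and $\mathfrak m(\widehat{\mathfrak c})=\mathfrak m$ by Parseval's identity. We obtain
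$$S_j[\psi](t)=2\sum_\xi\widehat{\mathfrak c}(\xi)\int\psi(r/K)e(tr-\xi r^2)\,dr.$$
For $\xi\approx R/K$, stationary phase evaluates the integral with an error $O(\xi^{-1/2}(RK)^{-1})$. For the other $\xi$, the integral is $O(K(RK+|\xi|K^2)^{-3})$. Hence, for $t\approx R$,
$$S_j[\psi](t)=\sqrt2\,e(-\tfrac18)\sum_{\xi>0}\widehat{\mathfrak c}(\xi)\,\xi^{-1/2}\psi\Big(\frac t{2K\xi}\Big)e\Big(\frac{t^2}{4\xi}\Big)+O(R^{-1/2}\|\psi\|_{C^m}).\tag{5.3}$$
This formula holds for all $j$ in our range. Now put $N=R/K$ and $\alpha=-1$. Since $K>R^{1/3}$, we have $R^{-2}\le N^{\alpha-2}$. So Lemma 2.1(ii), with $\phi(s)=s^2$, leads again to (5.2). ∎

Now fix $\psi\ge0$ supported in $[1/2,2]$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}r)=1$, and write $S_j=S_j[\psi]$. Put
$$d_i=2\mathfrak m\int\psi(r)\psi(2^ir)\,\frac{dr}r,\qquad\text{so that}\quad\sum_id_i=2\mathfrak m\log2.$$

**Lemma 5.3.** *Let $g\le j,j'\le J-g$. Let $u$ be a smooth function with $|u|\le1$ and $\|u'\|_2\lesssim2^{\min(j,j')-g}$. Then $\langle S_ju\rangle$ and $\langle S_jS_{j'}u\rangle$ are $O(2^{-g})$, and so is $\langle S_j\overline{S_{j'}}u\rangle$ if $|j-j'|\ge3$. If $|j-j'|\le2$, then*
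$$\langle S_j\overline{S_{j'}}u\rangle=d_{j-j'}\langle u\rangle+o(1)$$
*as $R\to\infty$, uniformly in $j,j'$ and $u$.*

**Proof.** By (5.1), $S_j$ has a primitive of $L^2$ norm $O(2^{-j})$. An integration by parts gives the first assertion.

For smooth $\Psi$ supported in $[1/2,2]^2$ let
$$B^\pm_\Psi(t)=\sum_{y,y'}\frac{\mathfrak c(y)\mathfrak c(y')}{\sqrt{yy'}}\,\Psi(2^{-j}\sqrt y,2^{-j'}\sqrt{y'})\,e\big(t(\sqrt y\pm\sqrt{y'})\big).$$
Separate the variables by a Fourier series expansion of $\Psi$. Lemma 5.2 then gives $\|B_\Psi^\pm\|_2\lesssim\|\Psi\|_{C^{m'}}$ for a fixed $m'$.

Suppose that $|2^jr\pm2^{j'}r'|\gtrsim\delta2^{\max(j,j')}$ on the support of $\Psi$. Then $B_\Psi^\pm$ has a primitive $2^{-\max(j,j')}B^\pm_{\tilde\Psi}$, with $\tilde\Psi$ bounded in terms of $\Psi$ and $\delta$. Integration by parts gives
$$\langle B_\Psi^\pm u\rangle=O_\delta(2^{-g}).\tag{5.4}$$
This proves the second and third assertions.

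Let $|j-j'|\le2$. Take $\chi\in C_0^\infty(\mathbb R)$ equal to 1 near 0, and put
$$\Psi(r,r')=\psi(r)\psi(r')\chi\big((r-2^{j'-j}r')/\delta\big).$$
By (5.4) it suffices to show that
$$\lim_{\delta\to0}\limsup_{R\to\infty}\ \sup_{j,j'}\|B_\Psi^--d_{j-j'}\|_2=0.\tag{5.5}$$

Choose $N$ and $\alpha$ as in the proof of Lemma 5.2, and note that $N\ge2^g\to\infty$. If $2^j>R^{1/3}$, separate variables and apply (5.3) in both. Up to $O_\delta(R^{-1/2})$ in $L^2$, this replaces $B_\Psi^-$ by
$$2\sum_{\xi,\xi'}\frac{\widehat{\mathfrak c}(\xi)\overline{\widehat{\mathfrak c}(\xi')}}{\sqrt{\xi\xi'}}\,\Psi\Big(\frac t{2^{j+1}\xi},\frac t{2^{j'+1}\xi'}\Big)\,e\Big(\frac{t^2}{4\xi}-\frac{t^2}{4\xi'}\Big).$$
The argument of $\chi$ is a constant multiple of $t$. Hence the derivatives of the factor $\Psi$ with respect to $t/R$ are bounded independently of $\delta$.

In either range, the diagonal terms sum to $d_{j-j'}+o(1)$, because $\mathfrak m(\widehat{\mathfrak c})=\mathfrak m$. By Lemma 2.1(ii), the squared norm of the other terms is bounded by a constant times (5.2), with the additional condition
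$$0<|x_1-x_3|\lesssim\delta N.$$
There are three kinds of solutions.

* Trivial solutions with $0<|x_1-x_3|\le N^{-1/2}$ have $x_1$ and $x_3$ in incommensurable progressions. By Weyl's equidistribution theorem they number $o(N^2)$.
* The other trivial solutions number $O(\delta N^2+N)$.
* Since $\varphi''\ne0$, the cone meets the hyperplane $x_1=x_3$ in a null set. By (3.1), the nontrivial solutions number at most $\omega(\delta+1/N)N^2$, where $\omega(s)\to0$ as $s\to0$.

This proves (5.5). ∎

**Proof of Proposition 5.1.** Let $L=\lfloor J^{1/5}\rfloor$. In $[g,J-g]$ choose successive blocks $I_1,\dots,I_M$, each of $L$ consecutive integers, separated by gaps of length $g$, with $M\sim J/L$. Put
$$X_b=(\log R)^{-1/2}\operatorname{Re}\sum_{j\in I_b}S_j,\qquad Y_b=X_1+\dots+X_b.$$
Only $o(J)$ dyadic scales have been omitted, so $\|G_{\mathfrak c}/\sqrt{\log R}-Y_M\|_2\to0$ by (5.1). Lemma 5.3 with $u=1$ gives $\|Y_M\|_2^2\to\mathfrak m$.

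Fix $\tau$ and let $u=\exp(i\tau Y_{b-1})$. By (5.1), $\|S_j'\|_2\lesssim2^j$, so $u$ satisfies the hypothesis of Lemma 5.3 for $j,j'\in I_b$. Uniformly in $b$, Lemmas 5.3 and 5.2 give
$$\langle X_bu\rangle=o(1/M),\qquad\langle X_b^2u\rangle=\frac{\mathfrak m}M\langle u\rangle+o(1/M),\qquad\langle|X_b|^3\rangle\lesssim L^3J^{-3/2}=o(1/M).$$
Expanding $\exp(i\tau X_b)$ to second order, we get
$$\langle e^{i\tau Y_b}\rangle=\Big(1-\frac{\mathfrak m\tau^2}{2M}\Big)\langle e^{i\tau Y_{b-1}}\rangle+o(1/M).$$
Iteration gives $\langle e^{i\tau Y_M}\rangle\to e^{-\mathfrak m\tau^2/2}$. ∎

## 6. Proof of Theorems 1.1 and 1.2

Let $K$ run through $1,2,4,\dots$. Suppose that for $K/2<|k|\le K$ we have $|m(k)|\le m_K$, and that $m(k)=0$ there unless $k/|k|\in Y_K$. By Lemma 2.1(ii),
$$\Big\|\sum_{k\ne0}m(k)h(k)^{-2}e(th(k))\Big\|_2^2\lesssim\sum_Km_K^2\,\mathfrak N(K,K/R;Y_K).\tag{6.1}$$
Put
$$\Sigma(h,\omega)=\sum_{0<|k|\le R}\omega(k)h(k)^{-2}e(th(k)),\qquad[\![G]\!]=\limsup_{R\to\infty}\frac{\|G\|_2}{\sqrt{\log R}}.$$
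Apply Lemma 2.2 with $\varepsilon=1/R$, and then (6.1) with $m_K\lesssim\min\{K/R,(R/K)^2\}$. Proposition 4.1(i) gives
$$\|F+\pi^{-1}\operatorname{Re}\Sigma(h,a)\|_2=O(1).\tag{6.2}$$

We claim that there are real elementary functions $\mathfrak c$ for which $[\![F+G_{\mathfrak c}]\!]$ is arbitrarily small.

Given $\eta>0$, choose $I$ with $|\bigcup_{i>I}Z_i|<\eta$, and let $\eta'>0$. For $i\le I$ choose smooth functions $0\le\chi_i\le1$ on $S^2$ with disjoint supports, such that $\chi_i=1$ near $Z_i$ and $|\operatorname{supp}\chi_i\setminus Z_i|<\eta'$. Extend them homogeneously, and put $a_i=a\chi_i$ and $a_0=a-\sum_{i=1}^Ia_i$.

The support of $a_0$ misses $Z_1,\dots,Z_I$. By (6.1) and Proposition 4.1(i), (ii),
$$[\![\Sigma(h,a_0)]\!]\lesssim\eta^c.\tag{6.3}$$

Next we show that, with $C_i$ independent of $\chi_i$,
$$[\![\Sigma(h,a_i)-\Sigma(h_i,a_i)]\!]\le C_i(\eta')^c.\tag{6.4}$$
We use Proposition 4.1(i) for both $h$ and $h_i$. The scales $K\le R^\delta$ contribute $O(\delta\log R)$ to the squared norms, and $\delta>0$ is arbitrary. So let $K>R^\delta$.

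If $k/|k|$ is within $K^{-1/2}$ of $Z_i$, then $h(k)-h_i(k)=O(K^{-m})$ for every $m$. These terms contribute $o(1)$ to the difference. The remaining directions form a set $Y_K$ with $|Y_K^{(C/K)}|\le2\eta'$ when $R$ is large. For these terms we apply (6.1) to each of the two sums, and (6.4) follows.

Finally let $r_i(n)=\sum_{q_i(k)=n}a_i(k)$. Up to $O(1)$ in $L^2$,
$$\Sigma(h_i,a_i)=\sum_{0<\theta_in\le R^2}\frac{r_i(n)}{\theta_in}\,e(t\sqrt{\theta_in}).$$
By Lemma 2.3 and (5.1), we may replace $r_i(n)$ by $\bar a_i\sqrt n\,\mathfrak S_{i,H}(n)$, where $\mathfrak S_{i,H}$ belongs to $q_i$. The error has seminorm tending to 0 as $H\to\infty$. Define
$$\mathfrak c=\sum_{i=1}^I\mathfrak c_i,\qquad\mathfrak c_i(\theta_in)=\pi^{-1}\theta_i^{-1/2}\bar a_i\,\mathfrak S_{i,H}(n).\tag{6.5}$$
Choosing $\eta$, then $\eta'$, then $H$, we obtain the claim from (6.2)–(6.4).

We thus have a sequence $\mathfrak c^{(\nu)}$ with $[\![F+G_{\mathfrak c^{(\nu)}}]\!]\to0$. The same sequence serves for every $W$, since $W$ enters the bounds for the seminorms only through the constant in Lemma 2.1. By Proposition 5.1 and the triangle inequality, $\mathfrak m(\mathfrak c^{(\nu)})^{1/2}$ is a Cauchy sequence. Its limit $\sigma(\Omega)$ equals $\lim\|F\|_2/\sqrt{\log R}$. Characteristic functions are continuous under $L^2$ approximation, so parts (i) and (ii) of Theorem 1.2 follow.

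If $Z=\emptyset$ we can take $\mathfrak c=0$, and $\sigma(\Omega)=0$. Suppose that $Z_1$ exists. As $H\to\infty$, the function (6.5) approaches
$$\pi^{-1}y^{-1/2}\sum_{i=1}^Ir_i(y/\theta_i)$$
in mean square, where $r_i$ is zero at nonintegers. All summands here are nonnegative, and $r_1(n)/\sqrt n$ has mean $\bar a_1$. By the Cauchy–Schwarz inequality,
$$\liminf_{H\to\infty}\mathfrak m(\mathfrak c)\ge(\bar a_1/(\pi\theta_1))^2.$$
Since $\chi_1=1$ on $Z_1$, the number $\bar a_1$ is bounded below independently of all choices. Hence $\sigma(\Omega)>0$, which proves (iii). ∎

**Proof of Theorem 1.1.** For the unit ball $a=1$, $\bar a=2\pi$ and $\mathfrak c=2\mathfrak S_H$. The number $|G(b/s)|^2$ equals $s^{-3}$, $0$ or $8s^{-3}$ according as $s$ is odd, $s\equiv2\pmod4$ or $4\mid s$. With $\phi$ denoting Euler's function, we get
$$\sigma(B)^2=4\Big(1+\sum_{j\ge2}2^{j-1}\cdot8\cdot2^{-3j}\Big)\sum_{s\text{ odd}}\frac{\phi(s)}{s^3}=4\cdot\frac43\cdot\frac{6\zeta(2)}{7\zeta(3)}=\frac{16\pi^2}{21\zeta(3)},$$
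in agreement with (1.1). ∎

## 7. Proof of Theorem 1.3

We assume the hypothesis of Theorem 1.3. Proposition 4.1(iii) controls the frequencies much smaller than $R$. For $|k|\approx R$ we need cancellation, which the following lemma provides.

**Lemma 7.1.** *Let $f_1$ be continuous with compact support in $(\mathbb R^3\setminus\{0\})^2$, and let $f_2$ be a Schwartz function with $\int f_2=0$. Then*
$$\lim_{K\to\infty}K^{-4}\sum_{x=(k,l)\in\mathbb Z^6}f_1(x/K)\,f_2\big(K(h(k)-h(l))\big)=0.\tag{7.1}$$

We first deduce the theorem. The Fourier transform of $W$ has integral $W(0)=0$. So Lemma 7.1 shows that for continuous $m$ with compact support in $\mathbb R^3\setminus\{0\}$,
$$\Big\|R^{-2}\sum_km(k/R)e(th(k))\Big\|_2\to0.\tag{7.2}$$

Apply Lemma 2.2 with $G=T_N$ and $\varepsilon=\eta/R$, where $\eta$ is small and fixed. The terms of $D_\varepsilon^\pm$ with $h(k)\le N$ differ from $T_N$ by $o(1)$. Split the other terms, by a partition of unity in $k/R$, into three ranges.

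* For $|k|\le2\delta R$, (6.1) and Proposition 4.1(iii) bound the squared norm by $O(N^{-c}+\delta^c)$.
* For $\delta R\le|k|\le2R/\delta$, the norm tends to 0 by (7.2).
* For $|k|\ge R/\delta$, the decay of $\widehat\varrho$ and Proposition 4.1(i) bound the squared norm by $O_\eta(\delta)$.

Letting $R\to\infty$, then $\delta\to0$, then $\eta\to0$, we obtain (1.2). By the Kronecker–Weyl theorem each $T_N$ has a limit distribution, and by (1.2) so does $F$. The mean square of $T_N$ is the part $\lambda\le N$ of the sum in (1.3), so (1.3) follows as well. ∎

The proof of Lemma 7.1 uses the following case of a theorem of Eskin, Margulis and Mozes. For a form $Q$ let $\lambda_Q$ be the measure $\delta(Q(y))\,dy$ on its null cone.

**Theorem** ([10], Theorem 2.5). *Let $\mathcal D$ be a compact set of quadratic forms of signature $(3,3)$ and determinant $-1$. Let $O=\{y:|y|<r(y/|y|)\}$ with $r$ positive and continuous, let $I$ be a bounded open interval, and let $\vartheta>0$. Then there is a finite set $\mathcal P\subset\mathcal D$ of multiples of rational forms with the following property. For every compact $\mathcal D'\subset\mathcal D\setminus\mathcal P$ there is $T_0$ such that, for $Q\in\mathcal D'$ and $T\ge T_0$,*
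$$\big|T^{-4}\operatorname{card}\{z\in\mathbb Z^6\cap TO:Q(z)\in I\}-\lambda_Q(O)|I|\big|\le\vartheta\lambda_Q(O)|I|.$$

We need a version for test functions. Let $\mathcal F$ be a bounded equicontinuous family of functions $f(y,s)$, supported in a fixed compact subset of $(\mathbb R^6\setminus\{0\})\times\mathbb R$, with $\int f(y,s)\,ds=0$ for all $y$. The sets $O\times I$ are closed under intersection, and their differences include arbitrarily small neighborhoods of every point with $y\neq0$. So $\mathcal F$ can be uniformly approximated by finitely many linear combinations of their indicator functions.

Consequently, for each $\vartheta>0$ there is a finite set $\mathcal P$ as above such that, for every $\delta>0$,
$$\Big|T^{-4}\sum_{z\in\mathbb Z^6}f(z/T,Q(z))\Big|\le\vartheta\tag{7.3}$$
whenever $f\in\mathcal F$, $Q\in\mathcal D$, $\operatorname{dist}(Q,\mathcal P)\ge\delta$ and $T\ge T_0(\delta)$.

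**Proof of Lemma 7.1.** By Proposition 3.1 and Lemma 2.1(i), the expression in (7.1) is $O(\sup_s(1+s^2)|f_2(s)|)$. We may therefore assume that $f_2$ has compact support. By a partition of unity we may also assume that all contributing $x$ lie in the set $\mathcal S_K$ of one patch. Near this patch
$$h(k)-h(l)=m(x)\big(x_*-x_0\varphi(p_x)\big),$$
with $m$ smooth, nonvanishing and homogeneous of degree 0.

Let $\omega\ge0$ be continuous, with integral 1 and support in the unit ball of $\mathbb R^4$. For $T\ge1$ the expression in (7.1) equals $\int\Xi(p)\,dp$, where
$$\Xi(p)=T^{-4}\sum_x\omega\big(K(p_x-p)/T\big)f_1(x/K)f_2\big(K(h(k)-h(l))\big).$$
The quantity $|\Xi(p)|$ is bounded by a constant times the average of $\nu_K$ over $B(p,2T/K)$. By Proposition 3.1, uniformly in $T$ and $K$,
$$\int_{\mathcal B}|\Xi|\,dp\lesssim|\mathcal B|^c\qquad\text{for every measurable set }\mathcal B.\tag{7.4}$$

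Fix $M$ and $T$, and suppose that $\beta_{K/T}(p)\le M$. Substitute $z=g_p^{K/T}x$. For the contributing terms $z/T$ lies in a fixed bounded set, which contains $O_{M,T}(1)$ points of $T^{-1}\Lambda_p^{K/T}$. By (4.1), uniformly in such $p$ as $K\to\infty$,
$$\Xi(p)=T^{-4}\sum_{z\in\Lambda_p^{K/T}}f_p(z/T,Q_p(z))+o(1).$$
Here $f_p$ is supported in $y_0>0$ and is given by
$$f_p(y,s)=\chi(y_*)\,\omega(y'/y_0)\,f_1(y_0\gamma(p))\,f_2\big(m(\gamma(p))s/y_0\big),$$
with a fixed cutoff $\chi$ equal to 1 on a large interval. Note that $\int f_p(y,s)\,ds=0$.

Write $\Lambda_p^{K/T}=B\mathbb Z^6$, with $B$ in a compact set of matrices depending only on $M$. Normalize the determinant of $Q_p\circ B$ and rescale $s$ accordingly. The forms $Q_p\circ B$ and the functions $f_p(B\,\cdot,\cdot)$ then lie in sets $\mathcal D$ and $\mathcal F$ as above, which depend only on $M$.

Let $\mathcal P$ correspond to $\vartheta=1/M$. If the form belonging to $p$ is within $\delta$ of $\mathcal P$, then $p$ is $(M',M'\delta)$-resonant at scale $K/T$, with $M'$ depending only on $M$. By Lemma 4.2 and (4.5), we can fix $\delta$ so small that these points have measure at most $1/M$ once $K/T$ is large. Then fix $T=T_0(\delta)$.

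The points with $\beta_{K/T}(p)>M$ have measure $O(M^{-4})$ by Lemma 3.2. At all remaining points, (7.3) gives $|\Xi(p)|\le1/M+o(1)$. By (7.4),
$$\limsup_{K\to\infty}\Big|\int\Xi\,dp\Big|\lesssim M^{-c}.$$
Since $M$ is arbitrary, the lemma follows. ∎
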